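# The canonical quantization of a symplectic quotient singularity is simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** Losev, Mason-Brown and Matvieievskyi conjectured that the canonical quantization of a conical symplectic singularity is a simple algebra. We prove this for $V/\Gamma$, where $\Gamma$ is an arbitrary finite subgroup of $\mathrm{Sp}(V)$. More generally, we show that the spherical symplectic reflection algebra with constant parameter $k$ is simple for $0\le k\le 2$, the canonical quantization being $k=1$. No larger interval works for all groups. The proof needs neither a symplectic resolution nor the classification of symplectic reflection groups.

## 1. Introduction: the simplicity problem

A *conical symplectic singularity* is an affine variety $X$ with symplectic singularities [Bea] such that $\mathbb C[X]$ is positively graded and its Poisson bracket is homogeneous of negative degree. A *filtered quantization* of $X$ is a filtered algebra together with an identification of its associated graded Poisson algebra with $\mathbb C[X]$.

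Losev [Los22] classified these algebras. Let $\widetilde X\to X$ be a $\mathbb Q$-factorial terminalization and put $\mathfrak P=H^2(\widetilde X^{\mathrm{reg}},\mathbb C)$. Each $\lambda\in\mathfrak P$ gives a filtered quantization $D_\lambda$, and all of them arise in this way. The algebra $D_0$ is called the *canonical quantization*. Losev, Mason-Brown and Matvieievskyi based their theory of unipotent ideals on it and made the following conjecture [LMBM, Conjecture 5.14].

**Conjecture.** The canonical quantization of a conical symplectic singularity is simple.

For covers of nilpotent orbits this amounts to the maximality of unipotent ideals, which is proved in [LMBM, MBM]. Further evidence is collected in [LMBM, §5.5]. The $\mathbb Q$-factorial terminal case is also stated in [Bel, Conjecture 7.5].

We consider the quotients $X=V/\Gamma$, where $V$ is a symplectic vector space and $\Gamma\le\mathrm{Sp}(V)$ is finite; compare [LMBM, Example 5.18]. Their quantizations are the spherical symplectic reflection algebras of Etingof and Ginzburg [EG]. These are simple for very general parameters [Los12a], and the corresponding sheaves of algebras on $\widetilde X$ are always simple [Los21]. Neither result decides what happens at $\lambda=0$.

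When $\Gamma$ is a complex reflection group, one can study simplicity by means of category $\mathcal O$ and Hecke algebras; see [Los14, BLNS]. A general $\Gamma$ preserves no Lagrangian subspace, so these tools are unavailable. To our knowledge the conjecture has remained open for this class. We prove:

**Theorem 1.1.** *For every finite subgroup $\Gamma\le\mathrm{Sp}(V)$, the canonical quantization of $V/\Gamma$ is simple.*

This is a special case of a statement about a line of parameters. Let $\mathcal S\subset\Gamma$ be the set of symplectic reflections, that is, of elements $s$ with $\operatorname{codim}V^s=2$. Let $\omega_s$ be the pullback of the symplectic form $\omega$ along the projection $V\to(V^s)^\perp$. Define
$$
\mathsf H_{t,k}=T(V)\rtimes\Gamma\Big/\Big\langle [u,v]-t\,\omega(u,v)-k\sum_{s\in\mathcal S}\omega_s(u,v)s\ \Big|\ u,v\in V\Big\rangle .
$$
Put $\mathsf A_k=e\mathsf H_{1,k}e$, where $e$ is the averaging idempotent of $\Gamma$. In this normalization the canonical quantization is $\mathsf A_1$.

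**Theorem 1.2.** *For every finite subgroup $\Gamma\le\mathrm{Sp}(V)$ and every real $k$ with $0\le k\le2$, the algebra $\mathsf A_k$ is simple.*

The interval is optimal among those valid for all $\Gamma$; see Remark 6.4. We do not treat non-constant parameters, and we do not prove the conjecture for singularities other than quotients.

The proof compares left and right modules. We construct a smooth symplectic variety $U$, birational to $X$, with a quantization $\mathcal A_k$. For $k>0$ we show that finite-dimensional right $\mathsf A_k$-modules survive localization to $U$, whereas finite-dimensional left modules do not. Since $\mathcal A_k$ is anti-isomorphic to $\mathcal A_{2-k}$, there can be no finite-dimensional modules for $0<k<2$. Restriction to slices then gives simplicity.

Our main tool is the *quaternionic rotation* of finite-dimensional modules, due to Griffeth [Gri1, Gri2]. We combine it with a vanishing theorem whose proof is modelled on the Kodaira–Nakano argument and its hyperkähler version in [Ver]. The study of $U$ borrows from [BKR]. The quantized bundle in Section 5 plays the part of Losev's quantized Procesi sheaf [Los21], although we construct it differently.

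## 2. Symplectic reflection algebras and periods

Let $\dim V=2n\geq2$. We write
$$
\Lambda=\mathsf H_{0,0}=\operatorname{Sym}(V)\rtimes\Gamma,\qquad Z=\operatorname{Sym}(V)^\Gamma,\qquad X=\operatorname{Spec}Z\cong V/\Gamma .
$$
The ring $Z$ is Gorenstein with rational singularities, and $\Lambda$ is a maximal Cohen–Macaulay $Z$-module. Let $X^\circ\subset X$ be the locus of free orbits. Its complement has codimension at least $2$.

Put $\mathbf H_k=\mathsf H_{\hbar,\hbar k}$ and $\mathbf A_k=e\mathbf H_ke$. These $\mathbb C[\hbar]$-algebras are graded by $\deg V=1$ and $\deg\hbar=2$. By the PBW theorem [EG] they are flat deformations of $\Lambda$ and $Z$. We set $R=\mathbb C[[\hbar]]$.

We use three known results.

**Theorem 2.1** (Etingof–Ginzburg, Brown–Gordon [EG, BG]). *The centre of $\mathsf H_{0,1}$ is an affine domain of dimension $2n$, and $\mathsf H_{0,1}$ is finite over it. Simple modules have dimension at most $|\Gamma|$, with equality precisely over the smooth locus of the centre. Over this locus $\mathsf H_{0,1}$ is an Azumaya algebra.*

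A *formal quantization* of a smooth symplectic variety is a sheaf of flat, complete $R$-algebras which deforms the structure sheaf and induces its Poisson bracket. Suppose $\mathbb C^\times$ acts and the symplectic form has weight $2$. The quantization is *graded* if the action lifts to it, rationally modulo each power of $\hbar$, with $\hbar$ of weight $2$. Its period is then of the form $\hbar\lambda$ with $\lambda$ in the second de Rham cohomology. We refer to $\lambda$ as the period.

**Theorem 2.2** (Bezrukavnikov–Kaledin, Losev; see [BK], [Los12b, §2], [BPW, §3]). *On such a variety with $H^1(\mathcal O)=H^2(\mathcal O)=0$, there is up to isomorphism exactly one graded formal quantization $\mathcal D_\lambda$ of each period $\lambda$. There is an equivariant anti-isomorphism $\mathcal D_\lambda\to\mathcal D_{-\lambda}$ which sends $\hbar$ to $-\hbar$ and is the identity modulo $\hbar$.*

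Periods are defined in [BK] for families over a base. They commute with specialization and with restriction to open subsets.

The algebra $D_\lambda$ of the introduction comes from the quantization of $\widetilde X^{\mathrm{reg}}$ with period $\lambda$: one takes the $\mathbb C^\times$-finite global sections and sets $\hbar=1$.

**Theorem 2.3** (Losev [Los22, §3]). *There is a finite group $W\le \mathrm{GL}(\mathfrak P)$ such that $D_\lambda\cong D_\mu$ as filtered quantizations if and only if $\mu\in W\lambda$. For $X=V/\Gamma$ there is $\rho\in\mathfrak P$ with $\mathsf A_k\cong D_{(k-1)\rho}$ as filtered quantizations for all $k\in\mathbb C$.*

The last assertion is the constant parameter case of the formula in loc. cit. The coordinates of the period are, up to normalization, the traces of $1+k\sum_{1\ne s\in\Gamma'}s$ on the non-trivial irreducible representations of the Kleinian stabilizers $\Gamma'\le\Gamma$. Each of these traces is a constant multiple of $1-k$.

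For $b\in V$, let $\Gamma_b$ be its stabilizer and put $V_b=(V^{\Gamma_b})^\perp$. The following reduction is standard.

**Lemma 2.4.** *If $\mathsf A_k$ is not simple, then for some $b$ with $\Gamma_b\ne1$ the algebra $\mathsf H_{1,k}(V_b,\Gamma_b)$ has a finite-dimensional simple module with non-zero $\Gamma_b$-invariants.*

*Proof.* Let $I$ be a proper non-zero ideal of the domain $\mathsf A_k$. After intersecting it with its image under $v\mapsto-v$, we may assume that it is stable under this automorphism. It then gives a proper non-zero homogeneous ideal $\mathbf I\subset\mathbf A_k$ with $\hbar$-torsion-free quotient.

The image of $\mathbf I$ in $Z$ is a proper non-zero Poisson ideal. Its zero set is therefore a union of stabilizer strata [BG]. Choose $b$ whose stratum is open in this zero set. Then $\Gamma_b\ne1$.

By [Los12a, Theorem 1.2.1], the completion of $\mathbf A_k$ at $b$ is the completed tensor product of the formal Weyl algebra of $V^{\Gamma_b}$ with the completion $\mathbf A'$ of $\mathbf A_k(V_b,\Gamma_b)$ at $0$. Closed ideals of this tensor product with $\hbar$-torsion-free quotient are induced from $\mathbf A'$ [Los10, Lemma 3.4.3]. Thus $\mathbf I$ determines a non-zero $\hbar$-torsion-free quotient of $\mathbf A'$. By the choice of $b$, this quotient is finite-dimensional modulo $\hbar$, hence finite and free over $R$.

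Rescaling the generators, we see that $\mathsf A_k(V_b,\Gamma_b)$ has a non-zero finite-dimensional module over $\mathbb C((\hbar^{1/2}))$. By the Nullstellensatz it has one over $\mathbb C$. The induced $\mathsf H_{1,k}(V_b,\Gamma_b)$-module is finite-dimensional and has non-zero invariants, and so does one of its composition factors. ∎

## 3. Quaternionic rotation

All modules in this section are finite-dimensional, and all Hermitian metrics are $\Gamma$-invariant.

### 3.1. Harmonic modules

Since $\Gamma$ lies in a compact symplectic group, it commutes with an antilinear map $j\colon V\to V$ such that
$$
j^2=-1,\qquad \omega(ju,jv)=\overline{\omega(u,v)},\qquad \omega(u,ju)>0\quad(u\ne0).
$$
Fix a symplectic basis $x_1,\dots,x_n,y_1,\dots,y_n$ with $y_p=jx_p$. We also denote it by $v_1,\dots,v_{2n}$. It is orthonormal for a $\Gamma$-invariant metric on $V$.

Let $E$ be a $\Gamma$-module with a metric. The space $\mathbb A(E)=\operatorname{Hom}_\Gamma(V,\operatorname{End}E)$ parametrizes the $T(V)\rtimes\Gamma$-module structures on $E$. For $a\in\mathbb A(E)$ set
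$$
a'(v)=-a(jv)^* .
$$
The map $a\mapsto a'$ is antilinear and $a''=-a$. Define $\operatorname{End}(E)$-valued $2$-forms on $V$ by
$$
C_a(u,v)=[a(u),a(v)],\qquad \Phi_a(u,v)=[a(u),a'(v)]+[a'(u),a(v)].
$$
Then
$$
C_{a+za'}=C_a+z\Phi_a+z^2C_{a'}.\tag{3.1}
$$
Put $\kappa=\sum_{s\in\mathcal S}\omega_s\,s$ and $\omega_{t,k}=t\omega+k\kappa$. For any $\operatorname{End}(E)$-valued $2$-form $F$ write
$$
F^\dagger(u,v)=F(ju,jv)^*,\qquad \langle F\rangle=\sum_pF(x_p,y_p).
$$
The definitions give $C_{a'}=-C_a^\dagger$ and $\Phi_a^\dagger=\Phi_a$, as well as $\omega_{t,k}^\dagger=\omega_{t,k}$ for real $t,k$. Moreover,
$$
\langle\Phi_a\rangle=\sum_{p=1}^{2n}[a(v_p),a(v_p)^*],\qquad \langle\omega_{t,k}\rangle=nt+k\sum_{s\in\mathcal S}s .
$$

Let $t,k$ be real. A $\Lambda$-module $(E,\alpha)$ is *harmonic of type $(t,k)$* if it has a metric for which $\Phi_\alpha=\omega_{t,k}$. By (3.1), the action $\alpha+z\alpha'$ then makes $E$ an $\mathsf H_{zt,zk}$-module. For $z=1$ we denote this module by $E^\sharp$.

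We use King's notion of stability [Kin] for the integer-valued function
$$
\theta(E)=\sum_{s\in\mathcal S}\operatorname{tr}_E(s).
$$
Thus a module is *semistable* if $\theta$ vanishes on it and is non-negative on its submodules. A non-zero semistable module is *stable* if $\theta$ is positive on its proper non-zero submodules. Semistable modules form an abelian category which is closed under extensions, and its simple objects are the stable modules.

Finally, define a symmetric bilinear form and a number by
$$
B(F,G)=\sum_{p<q}\operatorname{tr}(F\wedge G)(x_p,y_p,x_q,y_q),\qquad \delta(E)=B(\kappa,\kappa).
$$
The number $\delta(E)$ is a fixed linear combination of the traces $\operatorname{tr}_E(rs)$ with $r,s\in\mathcal S$, so it is additive in $E$. Since $\omega_s\wedge\omega_{s^{-1}}=0$, we have $\delta(\mathbb C\Gamma)=0$.

The next proposition is the part of Griffeth's theorem [Gri2, Theorem 1.1 and Lemma 2.2] that we need. We include the argument in our conventions.

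**Proposition 3.1** (Griffeth).

(a) *For real $t,k$, every finite-dimensional simple $\mathsf H_{t,k}$-module is of the form $E^\sharp$ with $E$ harmonic of type $(t,k)$.*

(b) *A stable $\Lambda$-module $S$ satisfies $\delta(S)\le0$. If $\delta(S)=0$, then $S$ is harmonic of type $(0,k)$ for every $k>0$.*

(c) *For stable $S$ with $\delta(S)=0$, the $\mathsf H_{0,1}$-module $S^\sharp$ is simple and determines $S$ up to isomorphism.*

*Proof.* Expanding the wedge product shows that
$$
B(F,F)=|\langle F\rangle|^2-\sum_{p<q}|F(v_p,v_q)|^2\qquad\text{if }F=F^\dagger,\tag{3.2}
$$
where the norms are Hilbert–Schmidt norms.

For any action $a$, cyclicity of the trace gives $B(C_a,C_a)=0$. The scalar form $\operatorname{tr}(C_a(u,v)s)$ vanishes for $u\in V^s$, so it is proportional to $\omega_s$. Together with $\operatorname{tr}C_a=0$, this gives $B(C_a,\omega_{t,k})=0$. Applying both identities to $a+za'$ and comparing coefficients, we obtain
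$$
B(\Phi_a,\Phi_a)=-2B(C_a,C_{a'}),\qquad B(\Phi_a,\omega_{t,k})=0.\tag{3.3}
$$

(a) Let $\beta$ be the action on the simple module. Its orbit under $\operatorname{Aut}_\Gamma(E)$ is closed, so by the Kempf–Ness theorem [KN] there is a metric with $\langle\Phi_\beta\rangle=0$. We have $C_\beta=\omega_{t,k}=-C_{\beta'}$. Hence $B(\Phi_\beta,\Phi_\beta)=2B(C_\beta,C_\beta)=0$, and (3.2) gives $\Phi_\beta=0$. Put $\alpha=(\beta-\beta')/2$. Then $C_\alpha=0$ and $\alpha+\alpha'=\beta$, so $\Phi_\alpha=\omega_{t,k}$ by (3.1).

(b) Let $\alpha$ be the action on $S$. By [Kin, Proposition 6.5], applied to the McKay quiver, there is a metric with $\langle\Phi_\alpha\rangle=\langle\kappa\rangle$, unique up to a scalar. Put $F=\Phi_\alpha-\kappa$. Equations (3.2) and (3.3) give
$$
\delta(S)=B(F,F)=-\sum_{p<q}|F(v_p,v_q)|^2 .
$$
This proves the inequality and the case $k=1$. For other $k>0$, apply this case to the stable action $k^{-1/2}\alpha$ and rescale.

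(c) For $\beta=\alpha+\alpha'$ we have $\Phi_\beta=2(C_{\alpha'}-C_\alpha)=0$. If $\pi$ is the orthogonal projection onto a $\beta$-submodule, then
$$
0=\operatorname{tr}(\pi\langle\Phi_\beta\rangle)=\sum_p|\pi\beta(v_p)(1-\pi)|^2 .
$$
So $\pi$ commutes with $\beta$, hence with $\beta'$ and $\alpha$. By stability, $\pi$ is $0$ or $1$. Finally, two isomorphic actions with $\langle\Phi_\beta\rangle=0$ are unitarily equivalent by [KN], and then so are the actions $(\beta-\beta')/2$. ∎

By (b) and additivity, if a semistable $\Lambda$-module is isomorphic to $\mathbb C\Gamma$ as a $\Gamma$-module, then all its stable factors have $\delta=0$.

### 3.2. A vanishing theorem

**Proposition 3.2.** *Let $M$ and $N$ be harmonic of types $(t_M,k)$ and $(t_N,k)$.*

(a) *If $(t_M-t_N)(n-i)>0$, then $\operatorname{Ext}^i_\Lambda(M,N)=0$.*

(b) *If $t_M=t_N=t$, then $\operatorname{Ext}^i_\Lambda(M,N)\cong\operatorname{Ext}^i_{\mathsf H_{t,k}}(M^\sharp,N^\sharp)$ for all $i$.*

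*Proof.* Let $\xi_p,\eta_p$ be the basis of $V^*$ dual to $x_p,y_p$. Let $X_p$ act on $\operatorname{Hom}(M,N)$ by $\varphi\mapsto\alpha_N(x_p)\varphi-\varphi\alpha_M(x_p)$, and define $Y_p$ likewise. On the spaces
$$
K^i=\big(\textstyle\bigwedge^iV^*\otimes\operatorname{Hom}(M,N)\big)^\Gamma
$$
consider the operators
$$
d=\sum_p(\xi_pX_p+\eta_pY_p),\qquad d'=\sum_p(\eta_pX_p^*-\xi_pY_p^*),\qquad L=\omega\wedge- .
$$
Here $(K^\bullet,d)$ is the Koszul complex computing $\operatorname{Ext}_\Lambda(M,N)$, and $d'$ is built in the same way from $\alpha'$. We have $d^2=d'^2=0$ and
$$
(dd'+d'd)\varphi=(t_N-t_M)L\varphi+k\sum_{s\in\mathcal S}\omega_s\wedge(s_N\varphi-\varphi s_M).
$$
Each term of the last sum is zero. Indeed, $\omega_s\wedge\varphi$ is fixed by the diagonal action of $s$, while $s$ acts trivially on $\omega_s\wedge\bigwedge V^*$. So the coefficients of $\omega_s\wedge\varphi$ commute with $s$. Therefore
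$$
dd'+d'd=(t_N-t_M)L .\tag{3.4}
$$

The commutators of $L$ with contraction by $x_p$ and by $y_p$ give $[d^*,L]=d'$ and $[d'^*,L]=-d$. Taking adjoints, we get $[L^*,d]=d'^*$ and $[L^*,d']=-d^*$. We also have $[L^*,L]=n-i$ on $K^i$. Let $\Delta$ and $\Delta'$ be the Laplacians of $d$ and $d'$. The commutator of $L^*$ with (3.4) now reads
$$
\Delta=\Delta'+(t_M-t_N)(n-i)\qquad\text{on }K^i.\tag{3.5}
$$
As $\Delta'\ge0$, this proves (a).

Suppose $t_M=t_N=t$. The same cancellation shows that the Koszul differential on $\mathsf H_{t,k}\otimes_{\mathbb C\Gamma}(\bigwedge^\bullet V\otimes M^\sharp)$ has square zero. By the PBW theorem this complex is a projective resolution of $M^\sharp$. Hence $(K^\bullet,d+d')$ computes $\operatorname{Ext}_{\mathsf H_{t,k}}(M^\sharp,N^\sharp)$. Since $dd'^*+d'^*d=[L^*,d^2]=0$, its Laplacian is $\Delta+\Delta'=2\Delta$. This proves (b). ∎

For any finite-dimensional $\Lambda$-modules, wedge product and trace give a duality of Koszul complexes, so that
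$$
\operatorname{Ext}^i_\Lambda(M,N)^*\cong\operatorname{Ext}^{2n-i}_\Lambda(N,M).\tag{3.6}
$$

### 3.3. A dimension estimate

Let $E$ be a $\Gamma$-module with $\theta(E)=0$. The space $\mathbb A(E)$ has the symplectic form
$$
\Omega(a,b)=\sum_p\operatorname{tr}\big(a(x_p)b(y_p)-a(y_p)b(x_p)\big),
$$
and $a\mapsto\langle C_a\rangle$ is a moment map for $\operatorname{Aut}_\Gamma(E)$. Let $\mathfrak M(E)$ be the quotient of the stable part of its zero fibre. This is a smooth symplectic variety. It contains the moduli space $\mathcal M(E)$ of stable $\Lambda$-modules as a closed subvariety. Since $Z$ acts on a stable $\Lambda$-module by scalars, there is a morphism $\mathcal M(E)\to X$.

**Lemma 3.3.** *The fibres of $\mathcal M(E)\to X$ are isotropic in $\mathfrak M(E)$. If $\delta(E)=0$ and $\dim E<|\Gamma|$, they have dimension less than $n$.*

*Proof.* There are finitely many simple $\Lambda$-modules over a given point of $X$. Choosing composition series, we see that the fibre is covered by the images of subvarieties of finitely many affine spaces $a_0+\mathbb A^+$. Here $a_0$ is a fixed block diagonal action and $\mathbb A^+$ consists of the strictly block upper triangular actions. The form $\Omega$ vanishes on $\mathbb A^+$, so the first claim follows by generic smoothness.

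By [HKLR, Kin], the variety $\mathfrak M(E)$ is the hyperkähler quotient of the irreducible solutions of
$$
\langle C_a\rangle=0,\qquad \langle\Phi_a\rangle=\langle\kappa\rangle
$$
by the group of unitary $\Gamma$-automorphisms of $E$. In terms of $\beta=a+a'$, these equations read $\langle C_\beta\rangle=\langle\kappa\rangle$ and $\langle\Phi_\beta\rangle=0$. Let $J$ be the complex structure for which $a\mapsto\beta$ is complex linear. It anticommutes with the original one. By [KN], $(\mathfrak M(E),J)$ is the moduli space of simple actions $\beta$ with $\langle C_\beta\rangle=\langle\kappa\rangle$.

Suppose $\delta(E)=0$ and $\dim E<|\Gamma|$. By Proposition 3.1, the subset $\mathcal M(E)$ lies in the $J$-complex subvariety $\mathcal N$ of simple $\mathsf H_{0,1}$-modules. By Theorem 2.1, the central character map on $\mathcal N$ has finite fibres and avoids the smooth locus. Thus $\dim\mathcal N<2n$.

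Consider an $m$-dimensional component of a fibre. Some non-empty open piece of its smooth locus lies in a single stratum of a finite stratification of $\mathcal N$ by smooth subvarieties. Let $T$ be a tangent space of this piece. Since $T$ is isotropic for $\Omega$, it is orthogonal to $JT$. The tangent space of the stratum contains $T\oplus JT$, so $2m<2n$. ∎

## 4. Stable modules of regular type

### 4.1. The stable locus

Take $E=\mathbb C\Gamma$ and $G=\operatorname{Aut}_\Gamma(E)$. Let $\mathcal R\subset\mathbb A(E)$ be the closure of the set of actions which make $E$ a simple $\Lambda$-module lying over $X^\circ$. It is irreducible, and $Z$ acts by scalars on each of its points.

The $G$-invariant functions on $\mathcal R$ are generated by traces of elements of $\Lambda$, and these traces lie in $Z$. So $\mathcal R/\!/G=X$, and
$$
Y=\mathcal R^{\mathrm{ss}}/\!/G\longrightarrow X
$$
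is projective and birational. Let $U\subset Y$ be the open subset of stable modules. Since $\dim eE=1$, it carries a universal bundle $P$ of $\Lambda$-modules with $eP=\mathcal O_U$. All of this is equivariant for the scaling action of $\mathbb C^\times$.

We will use the following form of the acyclicity lemma. On a smooth variety, a complex of vector bundles in homological degrees $0,\dots,r$ whose homology is supported in codimension at least $r$ has homology only in degree $0$.

**Lemma 4.1.** *The variety $U$ is smooth, and the symplectic form of $X^\circ$ extends to a symplectic form on $U$. The fibres of $U\to X$ have dimension at most $n$. On $U\times U$, evaluation gives an isomorphism*
$$
\operatorname{pr}_1^*P^*\otimes^{\mathbf L}_\Lambda\operatorname{pr}_2^*P\cong\mathcal O_{\mathrm{diag}} .\tag{4.1}
$$

*Proof.* For $y\in U$, the module $P_y^\sharp$ is simple of dimension $|\Gamma|$. By Theorem 2.1 and Proposition 3.1(c), distinct points of $U$ give distinct smooth Azumaya points of the centre. Proposition 3.2(b) therefore yields
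$$
\dim\operatorname{Ext}^1_\Lambda(P_y,P_y)=2n,\qquad \operatorname{Ext}^\bullet_\Lambda(P_y,P_{y'})=0\quad(y\ne y').
$$
The tangent space $T_yU$ embeds in the first group, and $\dim U=2n$. So $U$ is smooth and $T_yU$ is the space of harmonic elements of $K^1=\mathbb A(E)$.

The map $a\mapsto a'$ on $K^1$ intertwines $\Delta$ and $\Delta'$, which are equal by (3.5). It therefore preserves $T_yU$. Since $\Omega(a,a')=\sum_p|a(v_p)|^2$, the form $\Omega$ is non-degenerate on $U$. Over $X^\circ$ the actions can be diagonalized, which shows that $\Omega$ is a non-zero constant multiple of the standard form there. The bound on the fibres now follows from Lemma 3.3.

For (4.1) we argue as in [BKR]. The left side is represented by a Koszul complex of length $2n$ whose homology is supported on the diagonal. By the acyclicity lemma it is a sheaf. Its non-zero fibres are one-dimensional, so it is a line bundle on a thickening of the diagonal. On this thickening the two pullbacks of $P$ are locally isomorphic as families of $\Lambda$-modules. As $U$ embeds in the fine moduli scheme of stable modules, the thickening is the diagonal itself. ∎

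Let $X^1\subset X$ be the union of the stabilizer strata of codimension at most $2$. Its complement has codimension at least $4$. The singularities of $X^1$ are transversally Kleinian. It therefore has a unique $\mathbb Q$-factorial terminalization, namely the transversal minimal resolution; see [Kal, Nam].

**Lemma 4.2.** *The preimage $U^1$ of $X^1$ in $Y$ is contained in $U$ and is this resolution. Its complement has codimension at least $2$ both in $U$ and in $\widetilde X$.*

*Proof.* A module in $\mathcal R$ over a point of $X^1\setminus X^\circ$ is induced from a module $N$ of dimension $|\Gamma'|$, where $\Gamma'\le\mathrm{SL}_2$ is the stabilizer. Frobenius reciprocity gives $\dim N^{\Gamma'}=1$. Every submodule is induced from a submodule $N'\subset N$, and
$$
\theta(\operatorname{Ind}N')=[\Gamma:\Gamma']\big(|\Gamma'|\dim (N')^{\Gamma'}-\dim N'\big).
$$
This is non-zero when $0\ne N'\ne N$. So semistable modules over $X^1$ are stable. By Lemma 4.1, the map $U^1\to X^1$ is a projective crepant resolution.

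An exceptional divisor of $U$ or $\widetilde X$ over $X$ has discrepancy zero. By [IR], its centre is the image of the fixed space of an element of age one. In $\mathrm{Sp}(V)$ these elements are the symplectic reflections. So the centre meets $X^1$. ∎

**Lemma 4.3.** *The fibres of $Y\setminus U\to X$ have dimension less than $n$.*

*Proof.* The dimension vector of $E$ is indivisible. We may therefore perturb $\theta$ to a stability parameter for which every semistable point of $\mathcal R$ is stable, and is also $\theta$-semistable. The resulting quotient maps projectively and birationally to $Y$, hence onto $Y$. So every $y\in Y$ is represented by an indecomposable semistable module.

It follows that the stable factors $S_1,\dots,S_r$ of $y$ are connected by non-zero $\operatorname{Ext}^1$-groups. By Proposition 3.2(b), the modules $S_i^\sharp$ all have the same central character. Only finitely many simple $\mathsf H_{0,1}$-modules have a given central character. By Proposition 3.1(c), the factor $S_1$ therefore determines the tuple $(S_1,\dots,S_r)$ up to finitely many choices.

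The fibre of $Y\setminus U$ over $x\in X$ is covered, via direct sum, by subvarieties of finitely many products $\prod_i\mathcal M(E_i)_x$. Here $\delta(E_i)=0$ and $\dim E_i<|\Gamma|$. We have just shown that these subvarieties project to $\mathcal M(E_1)_x$ with finite fibres. The claim follows from Lemma 3.3. ∎

### 4.2. Detecting harmonic modules

The variety $U$ need not be proper over $X$. To show that it nevertheless detects harmonic modules of type $(1,k)$, we first work on $Y$. Let $q\colon\mathcal R^{\mathrm{ss}}\to Y$ be the quotient map and set
$$
\mathcal E=\big(q_*\mathcal O_{\mathcal R^{\mathrm{ss}}}\otimes\operatorname{End}E\big)^G .
$$
This is a coherent sheaf of algebras which restricts to $\mathcal End(P)$ on $U$. It comes with a homomorphism $\Lambda\to H^0(Y,\mathcal E)$ and a trace $\mathcal E\to\mathcal O_Y$.

**Lemma 4.4.**

(a) *For $y\in Y$, the simple modules of $\mathcal E/\mathfrak m_y\mathcal E$, viewed as $\Lambda$-modules, are the stable factors of $y$.*

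(b) *The morphism $\Lambda\to R\Gamma(Y,\mathcal E)$ has a left inverse in the derived category of right $\Lambda$-modules.*

*Proof.* (a) The closed orbit over $y$ is that of a module $N=\bigoplus_iS_i^{\oplus m_i}$, with the $S_i$ stable and pairwise non-isomorphic. Since $G$ is reductive, restriction to this orbit gives a surjection
$$
\mathcal E_y\longrightarrow(\operatorname{End}_{\mathbb C}N)^{\operatorname{Aut}_\Lambda N}=\prod_i\operatorname{End}_{\mathbb C}S_i .
$$
If $f$ lies in the kernel, then the non-leading coefficients of its characteristic polynomial vanish at $y$. By the Cayley–Hamilton theorem, $f$ is nilpotent modulo $\mathfrak m_y\mathcal E_y$. So the kernel maps onto the radical of $\mathcal E/\mathfrak m_y\mathcal E$.

(b) Since $X$ has rational singularities, pullback to a resolution of $Y$ gives a retraction $R\Gamma(Y,\mathcal O_Y)\to Z$. Represent it by a chain map $r$ from a Čech complex of $\mathcal O_Y$ to an injective resolution $I^\bullet$ of $Z$. The formula
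$$
f\longmapsto\big(a\mapsto r(\operatorname{tr}(fa))\big)
$$
defines a right $\Lambda$-linear chain map from the Čech complex of $\mathcal E$ to $\operatorname{Hom}_Z(\Lambda,I^\bullet)$.

The target is quasi-isomorphic to $\operatorname{Hom}_Z(\Lambda,Z)$, because $\Lambda$ is maximal Cohen–Macaulay and $Z$ is Gorenstein. The composite $\Lambda\to\operatorname{Hom}_Z(\Lambda,Z)$ is the trace pairing. It is a map of reflexive $Z$-modules which is an isomorphism over $X^\circ$, so it is an isomorphism. ∎

**Proposition 4.5.** *Let $k>0$ and let $M\ne0$ be harmonic of type $(1,k)$. Then $M^*\otimes_\Lambda P\ne0$, and $\operatorname{Tor}_i^\Lambda(M^*,P)=0$ for $i>0$.*

*Proof.* Use the Koszul resolution of $M$ to represent $\mathcal K=\mathcal E\otimes_\Lambda^{\mathbf L}M$ by a bounded complex of coherent sheaves on $Y$. Its homology is supported over the finite set $\operatorname{Supp}_ZM\subset X$.

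Let $y\in Y$. By Lemma 4.4(a), the right $\Lambda$-module $\mathcal E/\mathfrak m_y^r\mathcal E$ is an iterated extension of duals $S^*$ of stable factors of $y$. These factors are harmonic of type $(0,k)$. Proposition 3.2(a) gives
$$
\operatorname{Tor}_i^\Lambda(S^*,M)=\operatorname{Ext}^i_\Lambda(M,S)^*=0\qquad(i<n).
$$
So $\mathcal K/\mathfrak m_y^r\mathcal K$ has no homology in degrees below $n$. Inverse limits of finite-dimensional vector spaces are exact, and completion is faithfully flat. Hence $H_i(\mathcal K)=0$ for $i<n$.

By Lemma 4.4(b), the space $M$ embeds in the hypercohomology $\mathbb H^0(Y,\mathcal K)$. Therefore $H^i(Y,H_i(\mathcal K))\ne0$ for some $i\ge n$. The support of $H_i(\mathcal K)$ then has dimension at least $n$. By Lemma 4.3 it meets $U$.

On $U$ we have $\mathcal K=P\otimes(P^*\otimes_\Lambda^{\mathbf L}M)$. So $\operatorname{Ext}^\bullet_\Lambda(M,P_y)\ne0$ for some $y\in U$. By (3.6), also $\operatorname{Ext}^\bullet_\Lambda(P_y,M)\ne0$.

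Now consider the perfect complex $M^*\otimes_\Lambda^{\mathbf L}P$. Its derived fibre at $y$ has homology $\operatorname{Ext}^i_\Lambda(P_y,M)^*$ in degree $i$, so the complex is non-zero. These groups vanish for $i>n$ by Proposition 3.2(a). Locally, the complex is thus represented by vector bundles in degrees $0,\dots,n$. Its homology is supported on finitely many fibres of $U\to X$, and these have codimension at least $n$ by Lemma 4.1. The acyclicity lemma completes the proof. ∎

## 5. Quantization of the stable locus

**Proposition 5.1.** *For every $k\in\mathbb C$ there are a graded formal quantization $\mathcal A_k$ of $U$ and a sheaf $\mathcal P_k$ of $\mathbf H_k$–$\mathcal A_k$-bimodules with the following properties.*

(a) *The sheaf $\mathcal P_k$ is a flat, complete deformation of $P$. On each affine open set it is finitely generated and projective over $\mathcal A_k$.*

(b) *The right $\mathcal A_k$-module $e\mathcal P_k$ is free on a section $\mathbf 1$ lifting $1\in eP$. The rule $a\mathbf 1=\mathbf 1\iota(a)$ defines an equivariant homomorphism $\iota\colon\mathbf A_k\to H^0(U,\mathcal A_k)$ which deforms $Z\to H^0(U,\mathcal O_U)$.*

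*Both sheaves are specializations of sheaves over $\mathbb C[k]$, where $k$ is an indeterminate.*

*Proof.* Let $U_0=\operatorname{Spec}B_0$ be an affine open subset of $U$ and put $P_0=P(U_0)$. For any $B_0$-module $T$, adjunction and (4.1) give
$$
R\operatorname{Hom}_\Lambda(P_0,P_0\otimes_{B_0}T)=R\operatorname{Hom}_{B_0}(P_0^*\otimes_\Lambda^{\mathbf L}P_0,T)=T.\tag{5.1}
$$
In particular, $\operatorname{Ext}^1_\Lambda(P_0,P_0)=\operatorname{Ext}^2_\Lambda(P_0,P_0)=0$. Lifting order by order in $\hbar$, we obtain a flat, complete deformation $\mathcal P_k(U_0)$ of $P_0$ to an $\mathbf H_k$-module, unique up to isomorphism. The algebra
$$
\mathcal A_k(U_0)=\operatorname{End}_{\mathbf H_k}(\mathcal P_k(U_0))^{\mathrm{op}}
$$
is a flat, complete deformation of $B_0$. Over it, $\mathcal P_k(U_0)$ is finitely generated and projective, because this holds modulo $\hbar$.

Choose a lift $\mathbf 1\in e\mathcal P_k(U_0)$ of $1$. It freely generates $e\mathcal P_k(U_0)$ over $\mathcal A_k(U_0)$, as one checks modulo $\hbar$. For an affine open $U_1\subset U_0$, equation (5.1) shows that evaluation at $\mathbf 1$ is a bijection
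$$
\operatorname{Hom}_{\mathbf H_k}(\mathcal P_k(U_0),\mathcal P_k(U_1))\longrightarrow e\mathcal P_k(U_1).
$$
So there is a unique restriction map preserving $\mathbf 1$, and every endomorphism of $\mathcal P_k(U_0)$ extends uniquely to $\mathcal P_k(U_1)$. This defines presheaves on the affine open sets. Modulo each power of $\hbar$ they are iterated extensions of $P$, respectively $\mathcal O_U$, so they are sheaves. The homomorphism $\iota$ shows that $\mathcal A_k$ induces the required Poisson bracket on the dense subset $X^\circ$, hence on $U$.

The pair $(\mathcal P_k,\mathbf 1)$ is unique up to unique isomorphism, so the $\mathbb C^\times$-action lifts to it. The variety $U$ is covered by invariant affine open sets. On such a set the deformation can be carried out with graded modules, since the graded Ext-groups are direct summands of the ungraded ones. Hence the lifted action is rational modulo each power of $\hbar$.

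Finally, the same construction works over $\mathbb C[k]$. By uniqueness it commutes with specialization. ∎

**Proposition 5.2.** *There is an equivariant anti-isomorphism $\sigma\colon\mathcal A_k\to\mathcal A_{2-k}$ of sheaves on $U$ with $\sigma(\hbar)=-\hbar$. Moreover, $\iota$ identifies the $\hbar$-adic completion of $\mathbf A_k$ with $H^0(U,\mathcal A_k)$.*

*Proof.* Sections of a formal quantization extend uniquely across closed subsets of codimension at least $2$. This follows from the same property of $\mathcal O$, by induction on the power of $\hbar$. By Lemma 4.2, we may therefore work on $U^1$.

Since $X$ is Cohen–Macaulay with rational singularities and $\operatorname{codim}(X\setminus X^1)\ge4$, we have
$$
H^0(U^1,\mathcal O)=Z,\qquad H^1(U^1,\mathcal O)=H^2(U^1,\mathcal O)=0 .
$$
The first equality gives the assertion about $\iota$. The other two allow us to apply Theorem 2.2 to $U^1$.

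Lemma 4.2 also gives $H^2(U^1,\mathbb C)=\mathfrak P$. Let $\lambda(k)$ be the period of $\mathcal A_k|_{U^1}$. Then $\mathcal A_k|_{U^1}$ is the restriction of the quantization of $\widetilde X^{\mathrm{reg}}$ with this period. Taking global sections, we find $\mathsf A_k\cong D_{\lambda(k)}$ as filtered quantizations. By Theorem 2.3,
$$
\lambda(k)\in(k-1)W\rho\qquad\text{for all }k\in\mathbb C .
$$
The $\mathcal A_k$ form a family over $\mathbb C[k]$, so $\lambda(k)$ is polynomial in $k$. As $W$ is finite, there is a single $w\in W$ with $\lambda(k)=(k-1)w\rho$ for all $k$. Thus $\lambda(2-k)=-\lambda(k)$, and Theorem 2.2 provides $\sigma$. ∎

## 6. Left and right modules

Let $U_0=\operatorname{Spec}B_0\subset U$ be an affine open subset. The ring $\mathcal A_k(U_0)$ is noetherian and $\hbar$-adically complete, so its finitely generated modules are $\hbar$-adically separated.

Let $\mathcal T$ be a finitely generated $\mathcal A_k(U_0)$-module without $\hbar$-torsion. By a *finite submodule* of $\mathcal T$ we mean a finitely generated $R$-submodule which is stable under $\mathbf A_k$. Such a submodule is complete, so by Proposition 5.2 it is stable under all of $H^0(U,\mathcal A_k)$.

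### 6.1. Left modules

**Proposition 6.1.** *Let $k>0$. A finitely generated left $\mathcal A_k(U_0)$-module without $\hbar$-torsion has no non-zero finite submodule.*

*Proof.* Suppose $\mathbf N\subset\mathcal T$ is a non-zero finite submodule. Consider the $\mathbf H_k$-module
$$
\mathcal W=\mathcal P_k(U_0)\otimes_{\mathcal A_k(U_0)}\mathcal T .
$$
By Proposition 5.1 it is separated and has no $\hbar$-torsion. Moreover, $e\mathcal W=\mathcal T$ and $\mathcal W/\hbar\mathcal W=P(U_0)\otimes_{B_0}\mathcal T/\hbar\mathcal T$.

Since $\mathbf H_ke$ is finitely generated over $\mathbf A_k$, the submodule $\mathbf H_k(\mathbf 1\otimes\mathbf N)$ is finitely generated over $R$. Let $\mathbf E$ be its $\hbar$-saturation in $\mathcal W$. This is a separated torsion-free $R$-module of finite positive rank. As $R$ is complete, $\mathbf E$ is free. Its reduction $\overline E=\mathbf E/\hbar\mathbf E$ is a non-zero finite-dimensional $\Lambda$-submodule of $\mathcal W/\hbar\mathcal W$.

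Taking the trace of the relation $\sum_p[x_p,y_p]=\hbar(n+k\sum_ss)$ on $\mathbf E$ gives
$$
n\dim\overline E+k\,\theta(\overline E)=0 .
$$
Hence $\theta(\overline E)<0$.

By Krull's intersection theorem, there is an ideal $\mathfrak a\subset B_0$ of finite codimension such that $\overline E$ embeds in the quotient of $\mathcal W/\hbar\mathcal W$ by $\mathfrak a$. This quotient is an iterated extension of fibres of $P$, so it is semistable. Therefore $\theta(\overline E)\ge0$, a contradiction. ∎

### 6.2. Right modules

**Proposition 6.2.** *Let $k>0$, and suppose that $\mathsf H_{1,k}$ has a finite-dimensional simple module with non-zero $\Gamma$-invariants. Then for some $U_0$ there is a finitely generated right $\mathcal A_k(U_0)$-module without $\hbar$-torsion which has a non-zero finite submodule.*

*Proof.* By Proposition 3.1(a), the given module is $M^\sharp$ for some harmonic module $(M,\alpha)$ of type $(1,k)$. The action $\alpha+\hbar\alpha'$ makes $M[[\hbar]]$ a left module over the noetherian ring $\mathbf H_R=\mathbf H_k\otimes_{\mathbb C[\hbar]}R$. Let $\mathbf M=M^*[[\hbar]]$ be the dual right module.

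This action is polynomial in $\hbar$ and is simple at $\hbar=1$. By Burnside's theorem, $\mathbf M[\hbar^{-1}]$ is simple. Since $\mathbf Me\ne0$, it follows that
$$
\hbar^m\mathbf M\subset\mathbf Me\mathbf H_R\qquad\text{for some }m.\tag{6.1}
$$

By Proposition 4.5 we can choose $U_0$ with $M^*\otimes_\Lambda P(U_0)\ne0$. Put
$$
\mathcal T=\mathbf M\otimes_{\mathbf H_R}\mathcal P_k(U_0).
$$
This is a finitely generated right $\mathcal A_k(U_0)$-module, and it is non-zero modulo $\hbar$. Tensor a projective resolution of $\mathbf M$ with $\mathcal P_k(U_0)$ and reduce modulo $\hbar$. The long exact sequence of homology contains
$$
\operatorname{Tor}_1^\Lambda(M^*,P(U_0))\longrightarrow\mathcal T\xrightarrow{\ \hbar\ }\mathcal T .
$$
The first term vanishes by Proposition 4.5, so $\mathcal T$ has no $\hbar$-torsion.

The image $\mathbf N$ of $\mathbf Me\otimes\mathbf 1$ in $\mathcal T$ is a finite submodule. By (6.1) and Proposition 5.1(b), we have $\hbar^m\mathcal T\subset\mathbf N\cdot\mathcal A_k(U_0)$. Hence $\mathbf N\ne0$. ∎

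### 6.3. Conclusion

*Proof of Theorems 1.1 and 1.2.* Let $0<k<2$ and suppose that $\mathsf A_k$ is not simple. By Lemma 2.4, after replacing $(V,\Gamma)$ by some $(V_b,\Gamma_b)$, the hypothesis of Proposition 6.2 holds. We obtain a right $\mathcal A_k(U_0)$-module $\mathcal T$ with a non-zero finite submodule $\mathbf N$.

Through the anti-isomorphism $\sigma$ of Proposition 5.2, the module $\mathcal T$ becomes a finitely generated left $\mathcal A_{2-k}(U_0)$-module without $\hbar$-torsion. Since $\mathbf N$ is stable under all global sections, it is still a finite submodule. As $2-k>0$, this contradicts Proposition 6.1.

It remains to treat the endpoints. The algebra $\mathsf A_0$ is the ring of invariants of a finite group of outer automorphisms of the Weyl algebra, so it is simple [Mon]. Taking $\mathbb C^\times$-finite global sections in Proposition 5.2 gives $\mathsf A_{2-k}\cong\mathsf A_k^{\mathrm{op}}$, because the grading identifies the specializations $\hbar=1$ and $\hbar=-1$. So $\mathsf A_2$ is simple too. This proves Theorem 1.2.

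By Theorem 2.3, Theorem 1.1 is the case $k=1$. ∎

**Corollary 6.3.** *For $0\le k\le2$, every non-zero two-sided ideal of $\mathsf H_{1,k}$ contains $e$. In particular, every $\mathsf H_{1,k}$-module with a non-zero $\Gamma$-invariant vector is faithful.*

*Proof.* The algebra $\mathsf H_{1,k}$ is prime, since $\Lambda$ is. So for a non-zero ideal $I$, the ideal $eIe$ of $\mathsf A_k$ is non-zero. By Theorem 1.2 it contains $e$. ∎

**Remark 6.4.** Let $\Gamma=S_m$ act on the sum of its reflection representation and the dual. Then $\sum_s\omega_s=\frac m2\,\omega$. For $k=-2/m$, the trivial representation of $\Gamma$, with $V$ acting by zero, is therefore an $\mathsf H_{1,k}$-module. Hence neither $\mathsf A_{-2/m}$ nor $\mathsf A_{2+2/m}$ is simple. Letting $m$ grow, we see that $[0,2]$ cannot be replaced by a larger interval in Theorem 1.2.
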